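\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\textbf{Harnack inequality and time regularity for the linearized porous medium equation with measurable coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}
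\maketitle

\begin{abstract}
We prove the Harnack inequality and H\"older estimates for the parabolic equation $a(x,t)\pa_tu=\dv(A(x)\nabla u)$, where both $a$ and the symmetric matrix $A$ are merely measurable. The H\"older estimate in time requires only a Sobolev inequality. It therefore holds for the linearized porous medium and fast diffusion equations up to the boundary of every bounded domain. We deduce that bounded nonnegative solutions of the local or fractional fast diffusion equation in an arbitrary bounded domain are real analytic in time before extinction, uniformly up to the boundary. The same is true at all positive times for the fractional porous medium equation in $C^{1,1}$ domains, which answers a question of Bonforte, Figalli and Ros-Oton.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, $d(x)=\dist(x,\pa\Omega)$, and $L=-\dv(A(x)\nabla)$. This paper concerns the Dirichlet problem
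\begin{equation}\label{eq:weighted}
a(x,t)\,\omega(x)^p\,\pa_tu+Lu=F\quad\mbox{in }\Omega\times(-1,0],\qquad u=0\quad\mbox{on }\pa\Omega\times(-1,0],
\end{equation}
where $\omega$ is a positive weight vanishing at the boundary, and its interior model
\begin{equation}\label{eq:mixed}
a(x,t)\,\pa_tu-\dv(A(x)\nabla u)=0.
\end{equation}
The coefficients are measurable, $A$ is symmetric and independent of $t$, and
\begin{equation}\label{eq:ellip}
1\le a(x,t)\le\Lambda,\qquad \Lambda^{-1}|\xi|^2\le A(x)\xi\cdot\xi\le\Lambda|\xi|^2\quad\mbox{for all }\xi\in\R^n.
\end{equation}
The lower bound $1$ for $a$ is a normalization. No continuity of any kind is assumed.

These equations come from the Dirichlet problem for
\begin{equation}\label{eq:nonlinear}
\pa_tv^{p+1}+Lv=0,\qquad v\ge0,
\end{equation}
which is the fast diffusion equation if $p>0$ and the porous medium equation if $-1<p<0$. For the Laplacian in a smooth domain, $v$ is comparable to $d$ before the extinction time when $p>0$, by DiBenedetto-Kwong-Vespri \cite{DKV}, and after a waiting time when $p<0$, by Aronson-Peletier \cite{AP}. Thus $v$ solves \eqref{eq:weighted} with $\omega=d$, $F=0$ and $a=(p+1)(v/d)^p$. At this stage one knows that $a$ lies between two positive constants, and nothing more. Jin-Xiong \cite{JX} proved H\"older estimates for \eqref{eq:weighted} in smooth domains for $p>-1$, assuming that $\pa_ta$ belongs to a weighted $L^q$ space with $q$ large. For \eqref{eq:nonlinear} this assumption is a bound on $\pa_tv/v$, which is precisely what one would like to prove. Smoothness in time up to the boundary of a smooth domain was obtained, with additional nonlinear arguments, by Jin-Xiong \cite{JX1,JX2} and Jin-Ros-Oton-Xiong \cite{JRX}. For the fractional porous medium equation, Bonforte-Figalli-Ros-Oton \cite{BFR} proved interior $C^{1,\alpha}$ regularity in time and left $C^\infty$ regularity as an open problem, even in the interior. Recently Huo-Jin-Xiong \cite{HJX} showed that the quotient of the solution by the appropriate power of $d$ is H\"older continuous.

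Equation \eqref{eq:mixed} lies between the two classical regularity theories. If $a$ does not depend on $t$, it has divergence form and the De Giorgi-Nash-Moser theory applies \cite{Moser}. If $A$ is smooth, it has nondivergence form and the Krylov-Safonov theory applies \cite{KS}. The two theories cannot simply be combined: Chen-Safonov \cite{CS} showed that the H\"older estimate and the Harnack inequality both fail, already in one dimension, if $a$ and $A$ are allowed to be measurable functions of $(x,t)$. Positive results for time-dependent $a$, such as \cite{JX} and Paronetto \cite{Par}, require some regularity of $a$ in $t$. Bouton-Desvillettes-Dietert \cite{BDD}, following \cite{CGV,FMT}, treated measurable $a$ for $A=I$ and solutions that are monotone in time, by comparison with the heat equation. For other results on weighted equations of the type \eqref{eq:weighted}, see Guti\'errez-Wheeden \cite{GW}, Dong-Phan-Tran \cite{DPT} and Jin-Tu-Xiong-Zheng \cite{JTXZ}. To our knowledge the case \eqref{eq:ellip}, which is the one produced by \eqref{eq:nonlinear}, has remained open.

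We settle this case, both in the interior and at the boundary. Solutions of \eqref{eq:mixed} are H\"older continuous, and nonnegative solutions in $B_2\times(-4,0]$ satisfy
\[
\sup_{B_1\times(-3,-2)}u\le C(n,\Lambda)\inf_{B_1\times(-1,0)}u
\]
(Theorem \ref{thm:harnack}). If $\Omega$ is an \emph{arbitrary} bounded domain, $\omega=L^{-1}1$ is its torsion function, $p>-1$ and $F=0$, then solutions of \eqref{eq:weighted} satisfy
\[
|u(x,t)-u(x,s)|\le C\,\omega(x)\,|t-s|^\alpha\quad\mbox{in }\Omega\times[-1/2,0].
\]
In Lipschitz domains we obtain a boundary Harnack type H\"older estimate in both variables for all $p>-2$ (Theorem \ref{thm:boundary}). For the nonlinear equation \eqref{eq:nonlinear} these estimates lead to
\begin{equation}\label{eq:analyticintro}
|\pa_t^kv|\le C^k\,k!\,v\quad\mbox{in }\Omega,\qquad k=1,2,\dots,
\end{equation}
locally uniformly in $t$ (Theorem \ref{thm:analytic}). This holds for local and fractional fast diffusion in every bounded domain before extinction, and for the fractional porous medium equation in $C^{1,1}$ domains. The latter solves the problem posed in \cite{BFR}. By \cite{CS}, time independence of $A$ cannot simply be dropped. Our linear results do not contain those of \cite{JX}, where $A$ may depend on $t$ and lower order terms are present.

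\bigskip

The paper is arranged as follows.
\begin{itemize}
\item Section \ref{sec:forms} rewrites \eqref{eq:weighted} as $a\pa_tu+\cL u=f$, where $\cL$ comes from a Dirichlet form with a Sobolev inequality.
\item Section \ref{sec:strong} defines strong solutions, constructs them, and bounds them from both sides by the heat semigroup of $\cL$ in Theorem \ref{thm:existence}.
\item Section \ref{sec:bound} contains the $L^\infty$ estimates.
\item Section \ref{sec:holder} contains the central result, Theorem \ref{thm:time}: a Sobolev inequality alone implies H\"older continuity in time. No doubling property, Poincar\'e inequality on balls, or metric is needed. The interior and boundary estimates are proved there as well.
\item Section \ref{sec:nonlinear} is devoted to \eqref{eq:analyticintro}.
\end{itemize}

Our starting point is that the running maximum in time of any solution is a monotone subsolution of a heat equation in which $a$ does not appear. This makes the comparison used in \cite{BDD} available for all solutions. The main new step is Proposition \ref{prop:decay}, which shows that the $q$-th power of the $L^q$ norm of the oscillation in time decays at any prescribed rate once $q$ is large. It replaces the usual improvement of oscillation on cylinders.

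\section{Dirichlet forms and Sobolev inequalities}\label{sec:forms}

\subsection{Markov generators}

Let $(X,\mu)$ be a finite measure space, and write $\|\cdot\|_q$ for the norm of $L^q=L^q(X,\mu)$. Let $(\cE,\cF)$ be a Dirichlet form on $L^2$, that is, a closed, densely defined, symmetric, nonnegative form with $\cE(\phi^+\wedge1)\le\cE(\phi)$, where $\cE(\phi)=\cE(\phi,\phi)$. Let $\cL\ge0$ be the associated self-adjoint operator, and put
\[
P_\theta=e^{-\theta\cL},\qquad J_\va=(1+\va\cL)^{-1},\qquad \cL_\va=\cL J_\va=\va^{-1}(1-J_\va),\qquad P^\va_\theta=e^{-\theta\cL_\va}.
\]
The operators $P_\theta$, $J_\va$ and $P_\theta^\va$ preserve positivity and are contractions on every $L^q$. As $\va\to0$, $J_\va\to1$ and $P^\va_\theta\to P_\theta$ strongly in $L^2$. Also $\cE(\phi^+)\le\cE(\phi,\phi^+)$ for $\phi\in\cF$.

We say that $\cL$ satisfies a Sobolev inequality if, for some $\chi>1$ and $S>0$,
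\begin{equation}\label{eq:S}
\|\phi\|_{2\chi}^2\le S\,\cE(\phi)\quad\mbox{for all }\phi\in\cF.
\end{equation}
Set $N=2\chi/(\chi-1)>2$. By Varopoulos's theorem (see \cite[Section 2.4]{Davies}), \eqref{eq:S} implies
\begin{equation}\label{eq:ultra}
\|P_\theta\phi\|_\infty\le C\theta^{-\frac N{2q}}\|\phi\|_q,\qquad\theta>0,\ 1\le q<\infty.
\end{equation}
Since $\mu$ is finite, \eqref{eq:S} also gives $\cL\ge c>0$. Hence $\cL^{-1}=\int_0^\infty P_\theta\,\ud\theta$ satisfies
\begin{equation}\label{eq:green}
\|\cL^{-1}\phi\|_\infty\le C\|\phi\|_q\quad\mbox{for }q>N/2.
\end{equation}

\subsection{Weighted Sobolev inequalities}\label{sec:weights}

From now on $L$ may be either $-\dv(A\nabla)$ with zero boundary values (the local case), or $(-\Delta)^\sigma$, $0<\sigma<1$, with zero exterior values. Its form $(\cE_0,\cF_0)$ is a Dirichlet form on $L^2(\Omega,\ud x)$ and satisfies \eqref{eq:S}. Write $G=L^{-1}$. If $|E|>0$, then $G\one_E$ is bounded and positive a.e. We use three pairs $(g,\rho)$:
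\begin{itemize}
\item[(a)] $g=G1$ and $\rho=g^p$, with $p>-1$;
\item[(b)] $g=G\one_E$ with $|E|>0$, and $\rho=g^p$, with $p>0$;
\item[(c)] $L$ is local, $\Omega$ is Lipschitz, $g=G\one_E$ for a ball $E\Subset\Omega$, and $\rho=d^p$, with $p>-2$.
\end{itemize}
In (a) and (b) nothing is assumed about $\pa\Omega$. The next statement is the ground state transformation, familiar from Davies-Simon \cite{DS}.

\begin{prop}\label{prop:transform}
In each case $\ud\mu=\rho g^2\,\ud x$ is a finite measure, and $\cE(w)=\cE_0(gw)$, with domain $g^{-1}\cF_0$, is a Dirichlet form on $L^2(\Omega,\mu)$ that satisfies \eqref{eq:S}. Its operator is $\cL w=(\rho g)^{-1}L(gw)$.
\end{prop}

\begin{proof}
Let $W=1/g$, $W=1$ and $W=d^{-2}$ in the three cases, respectively. Then
\begin{equation}\label{eq:hardy}
\int_\Omega\phi^2W\,\ud x\le C\cE_0(\phi)\quad\mbox{for }\phi\in\cF_0.
\end{equation}
This is Poincar\'e's inequality in (b) and Hardy's inequality in (c). In (a), let $J_\va$ be the resolvent of $L$. The Schur test gives $\int\phi J_\va\phi\le\int\phi^2J_\va g/g$. Hence $\cE_0(\phi)\ge\int\phi L_\va\phi\ge\int\phi^2(J_\va1)/g$, and Fatou's lemma applies.

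There is $\vartheta\in(0,1)$ such that $\rho g^{2-2\chi}\le CW^\vartheta$ for all $\chi>1$ close to $1$. Take $\vartheta>-p$ in (a), and any $\vartheta$ in (b). In (c) take $\vartheta>-p/2$, and use that $g\ge cd^\gamma$ for some $\gamma$, by a chain of Harnack inequalities. For $\phi=gw$ and $\chi$ close to $1$, H\"older's inequality, \eqref{eq:hardy} and the Sobolev inequality for $L$ give
\[
\int|w|^{2\chi}\ud\mu\le C\int|\phi|^{2\chi}W^\vartheta\le C\Big(\int\phi^2W\Big)^\vartheta\Big(\int|\phi|^{\frac{2(\chi-\vartheta)}{1-\vartheta}}\Big)^{1-\vartheta}\le C\cE_0(\phi)^\chi.
\]
This is \eqref{eq:S}, and the choice $w=1$ shows that $\mu$ is finite.

The form is closed because $\cF_0$ is complete for $\cE_0$. It is densely defined because a function $w$ with $|w|\le c$ is an a.e.\ limit of functions $((-c)\vee(\phi_j/g))\wedge c$ with $\phi_j\in\cF_0$. Finally, let $0\le\phi\in\cF_0$ and $\psi=(\phi-g)^+$. Since $Lg\ge0$, we have $\cE_0(\phi,\psi)\ge\cE_0(\phi-g,\psi)\ge\cE_0(\psi)$. Thus $\cE_0(\phi\wedge g)=\cE_0(\phi-\psi)\le\cE_0(\phi)$, which gives the Markov property.
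\end{proof}

\section{Strong solutions}\label{sec:strong}

\subsection{Definitions}

In this section $\cL$ comes from any Dirichlet form, and \eqref{eq:S} is not needed. Let $I=[t_0,t_1]$, let $a$ be measurable on $X\times I$ with $1\le a\le\Lambda$, and consider
\begin{equation}\label{eq:abstract}
a\,\pa_tu+\cL u=f\quad\mbox{in }X\times I.
\end{equation}

\begin{defn}
A strong solution of \eqref{eq:abstract} is a function $u\in H^1(I;L^2)\cap L^2(I;D(\cL))$ that satisfies the equation a.e.
\end{defn}

For $u\in H^1(I;L^2)$ we always use the representative for which $u(x,\cdot)$ is absolutely continuous for a.e.\ $x$. The symbols $\max_Iu$, $\min_Iu$ and $\osc_Iu$ refer to the variable $t$ only, so they denote functions of $x$. We have
\begin{equation}\label{eq:trace}
\|\max_I|u|\,\|_2\le\|u(t_0)\|_2+|I|^{1/2}\|\pa_tu\|_{L^2(X\times I)}.
\end{equation}

\subsection{Running maxima}

We first work with the bounded operator $\cL_\va=\kappa(1-J)$, where $\kappa=1/\va$ and $J=J_\va$. Call $u\in H^1(I;L^2)$ an $\va$-subsolution if $a\pa_tu+\cL_\va u\le0$, and define $\va$-supersolutions and $\va$-solutions similarly. The Cauchy problem is now a linear ordinary differential equation in $L^2$, so it is uniquely solvable. An $\va$-subsolution satisfies $\pa_tu^+\le\kappa Ju^+$. By Gronwall's inequality, the comparison principle holds.

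\begin{defn}
A function $s\mapsto\eta_s$ in $H^1([0,T];L^2)$ is an envelope if $\pa_s\eta\ge0$ and $\cL_\va\eta\le\Lambda\pa_s\eta$.
\end{defn}

\begin{lem}\label{lem:envelope}
\begin{itemize}
\item[(i)] If $u$ is an $\va$-subsolution on $[-T,0]$, then $M_s=\max_{[-s,0]}u$ is an envelope.
\item[(ii)] Sums of envelopes are envelopes. If $\eta$ is an envelope and $k\ge0$, so is $(\eta-k)^+$.
\item[(iii)] Let $\eta$ be an envelope and $w$ the $\va$-solution with $w(t_0)=\eta_s$. Then, for $0\le h\le\theta$,
\[
\eta_{s-\Lambda h}\le w(t_0+h)\le P^\va_\theta\eta_{s+\Lambda\theta},
\]
each inequality holding whenever its subscript lies in $[0,T]$. In particular $\eta_s\le P^\va_\theta\eta_{s+\Lambda\theta}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Clearly $\pa_sM\ge0$, and $|\pa_sM_s|\le|\pa_tu(-s)|$. For a.e.\ $x$, the functions $u$, $Ju$, $M$ and $JM$ are continuous in time, and $Ju(x,t)\le JM_s(x)$ for all $t\in[-s,0]$ and all $s$. Fix such an $x$, and let the maximum $M_s(x)$ be attained at $t$. Then $\cL_\va M_s(x)\le\cL_\va u(x,t)$.

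If $t>-s$, then $\cL_\va u(x,t)\le0$. Otherwise, by the continuity of $\cL_\va u(x,\cdot)$, the function $u(x,\cdot)$ would be strictly decreasing just before $t$. It remains to consider those $s$ for which $M_s(x)=u(x,-s)$. For a.e.\ such $s$ we have $\pa_sM_s(x)=-\pa_tu(x,-s)$, and so $\cL_\va u(x,-s)\le a\,\pa_sM_s(x)\le\Lambda\pa_sM_s(x)$.

(ii) Since $J1\le1$, we have $\cL_\va(\eta-k)^+\le\one_{\{\eta>k\}}\cL_\va\eta$.

(iii) Because $a\ge1$, the function $t\mapsto\eta_{s-\Lambda(t-t_0)}$ is an $\va$-subsolution. This gives the first inequality. Next, $H(h)=P^\va_h\eta_{s+\Lambda h}$ satisfies
\[
H'=P^\va_h(\Lambda\pa_s\eta-\cL_\va\eta)\ge0,\qquad H'+\cL_\va H=\Lambda P^\va_h\pa_s\eta\ge0.
\]
Hence $H(t-t_0)$ is an $\va$-supersolution, and $w(t_0+h)\le H(h)\le H(\theta)$.
\end{proof}

The next lemma says that positivity persists in time, up to a small error in $L^2$.

\begin{lem}\label{lem:persist}
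Let $w\ge0$ be an $\va$-solution on $[-1,0]$ with $\|w(t)\|_2\le m$ for all $t$. Let $0<h<1$, $t_1=-1+h$ and $0<K<\kappa$. Then there is a function $z\ge0$ on $X$ such that
\[
\|z\|_2^2\le\frac{\Lambda m^2}{2hK}\qquad\mbox{and}\qquad w(t)\ge e^{-K}(w(t_1)-z)\quad\mbox{for }t_1\le t\le0.
\]
\end{lem}

\begin{proof}
The energy $E(t)=\langle\cL_\va w,w\rangle$ satisfies $E\le m\|\cL_\va w\|_2$ and
\[
E'=-2\int a^{-1}(\cL_\va w)^2\,\ud\mu\le-\frac{2E^2}{\Lambda m^2}.
\]
Therefore $E(t_1)\le\Lambda m^2/(2h)$.

Put $\varrho=\kappa/(\kappa-K)$, $\psi_0=w(t_1)$, and $\psi_{j+1}=\min\{\psi_j,\varrho J\psi_j\}\ge0$. The functional
\[
\Phi(\psi)=\langle\cL_\va\psi,\psi\rangle-K\|\psi\|_2^2=(\kappa-K)\big(\|\psi\|_2^2-\varrho\langle J\psi,\psi\rangle\big)
\]
does not increase along this sequence. Indeed, with $\delta=\psi_j-\psi_{j+1}=(\psi_j-\varrho J\psi_j)^+$,
\[
\Phi(\psi_{j+1})-\Phi(\psi_j)=(\kappa-K)\big(-2\|\delta\|_2^2+\|\delta\|_2^2-\varrho\langle J\delta,\delta\rangle\big)\le0.
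\]
The decreasing limit $\psi$ satisfies $0\le\psi\le\psi_0$ and $\psi\le\varrho J\psi$, that is, $\cL_\va\psi\le K\psi$. From $-K\|\psi\|_2^2\le\Phi(\psi)\le\Phi(\psi_0)$ we see that $z=\psi_0-\psi$ obeys
\[
\|z\|_2^2\le\|\psi_0\|_2^2-\|\psi\|_2^2\le E(t_1)/K.
\]
Finally, $e^{-K(t-t_1)}\psi$ is an $\va$-subsolution that lies below $w$ at time $t_1$.
\end{proof}

\subsection{Existence, uniqueness and comparison}

Let $\cT_\va f$ be the solution of $a\pa_tw+\cL_\va w=f$ with $w(t_0)=0$. Multiplying by $\pa_tw$, as in the duality estimate of Pierre-Schmitt \cite{PS}, gives
\begin{equation}\label{eq:L2}
\|\pa_t\cT_\va f\|_{L^2(X\times I)}\le\|f\|_{L^2(X\times I)}.
\end{equation}
For any $u\in H^1(I;L^2)$ define
\[
u^\va=u-\cT_\va\big[(1-J_\va)(a\pa_tu)\big].
\]
Then $u^\va(t_0)=u(t_0)$. By \eqref{eq:trace} and \eqref{eq:L2}, $\max_I|u^\va-u|\to0$ in $L^2$. Moreover,
\begin{equation}\label{eq:approx}
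a\pa_tu^\va+\cL_\va u^\va=\cL_\va u+J_\va(a\pa_tu).
\end{equation}
If $u$ is a strong solution with $f=0$, the right side vanishes, so $u^\va$ is an $\va$-solution.

\begin{thm}\label{thm:existence}
\begin{itemize}
\item[(i)] For $f\in L^2(X\times I)$ there is a unique strong solution $\cT f$ of \eqref{eq:abstract} that vanishes at $t_0$. The operator $\cT$ satisfies \eqref{eq:L2}, preserves positivity, and $\cT1\le t-t_0$.
\item[(ii)] If $u$ is a strong solution with $f=0$ and $[t-\Lambda\theta,t]\subset I$, then
\begin{equation}\label{eq:sandwich}
P_\theta\Big(\min_{[t-\Lambda\theta,t]}u\Big)\le u(t)\le P_\theta\Big(\max_{[t-\Lambda\theta,t]}u\Big).
\end{equation}
The first inequality holds for every $u\in H^1(I;L^2)$ for which the right side of \eqref{eq:approx} is nonnegative for all $\va$.
\end{itemize}
\end{thm}

\begin{proof}
(i) By \eqref{eq:L2}, a subsequence of $w^\va=\cT_\va f$ converges weakly in $H^1(I;L^2)$ to some $w$. Then $J_\va w^\va\rightharpoonup w$ and $\cL J_\va w^\va=f-a\pa_tw^\va\rightharpoonup f-a\pa_tw$. Since the graph of $\cL$ is weakly closed, $w$ is a strong solution. If $u$ is the difference of two solutions, then $u^\va=0$, so $u=0$. The remaining properties hold for $\cT_\va$, the last two by comparison, and they pass to the limit.

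(ii) Apply Lemma \ref{lem:envelope}(i) to $\pm u^\va$, with $t$ as the origin of time. Then use Lemma \ref{lem:envelope}(iii) with $s=0$, and let $\va\to0$.
\end{proof}

\section{Boundedness of solutions}\label{sec:bound}

In this section we assume \eqref{eq:S}, fix $r>1+N/2$, and put $\beta=1-\frac{N+2}{2r}>0$. Constants depend only on $\Lambda$, $N$, $S$, $r$ and $\mu(X)$.

\begin{thm}\label{thm:krylov}
For $f\in L^r(X\times I)$ we have $\|\cT f\|_{L^\infty(X\times I)}\le C|I|^\beta\|f\|_{L^r(X\times I)}$.
\end{thm}

\begin{proof}
Since $\cT$ preserves positivity, $|\cT f|\le(\cT|f|^{r/2})^{2/r}(\cT1)^{1-2/r}$. With \eqref{eq:trace} and \eqref{eq:L2} this gives
\begin{equation}\label{eq:Lr}
\|\max_I|\cT f|\,\|_r\le|I|^{1-1/r}\|f\|_{L^r}.
\end{equation}
Fix $t\in I$. For $j\ge1$ let $T_j=2^{-j}|I|$, and let $f_j$ be $f$ multiplied by the indicator function of $(t-2T_j,t-T_j)\cap I$. Then $\cT f_j$ vanishes before time $t-2T_j$, and it solves the homogeneous equation after time $t-T_j$. By \eqref{eq:sandwich} with $\theta=T_j/\Lambda$, \eqref{eq:ultra}, and \eqref{eq:Lr} on $[t-2T_j,t]\cap I$,
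\[
\|\cT f_j(t)\|_\infty\le CT_j^{-\frac N{2r}}T_j^{1-\frac1r}\|f\|_{L^r}=CT_j^\beta\|f\|_{L^r}.
\]
Now sum over $j$.
\end{proof}

\begin{thm}\label{thm:bounded}
Let $u$ be a strong solution of \eqref{eq:abstract} on $[-1,0]$, and put
\[
\cN=\|u\|_{L^2(X\times(-1,0))}+\|f\|_{L^r(X\times(-1,0))}.
\]
Then $|u|\le C\cN$ in $X\times[-3/4,0]$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:krylov} we may subtract $\cT f$ and assume $f=0$. Let $\zeta(t)$ be smooth, with $\zeta(-1)=0$ and $\zeta=1$ on $[-7/8,0]$. Then $\zeta u=\cT(a\zeta'u)$, so $\|\max_{[-7/8,0]}|u|\,\|_2\le C\cN$. Apply \eqref{eq:sandwich} with $\theta=1/(8\Lambda)$, and then \eqref{eq:ultra}.
\end{proof}

\section{H\"older regularity}\label{sec:holder}

\subsection{Improvement of oscillations in time}

Put $\Gamma=1+\Lambda$. The following proposition holds for every Dirichlet form.

\begin{prop}\label{prop:decay}
For every $\delta>0$ there is $q_0$, depending only on $\delta$ and $\Lambda$, with the following property. If $q\ge q_0$ and $u$ is a bounded strong solution of $a\pa_tu+\cL u=0$ on $[-\Gamma\tau,0]$, then
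\[
\int_X\Big(\osc_{[-\tau/2,0]}u\Big)^q\ud\mu\le\delta\int_X\Big(\osc_{[-\Gamma\tau,0]}u\Big)^q\ud\mu.
\]
\end{prop}

\begin{proof}
Replacing $\cL$ by $\tau\cL$, we may take $\tau=1$. By comparison with constants, the functions $u^\va$ are uniformly bounded, so $\max|u^\va-u|\to0$ in $L^q$. It is therefore enough to treat a bounded $\va$-solution $u$, with $\va$ as small as we like. Write $P=P_1^\va$ and
\[
M_s=\max_{[-s,0]}u,\qquad m_s=\min_{[-s,0]}u,\qquad F_s=M_s-m_s.
\]
By Lemma \ref{lem:envelope}, $M$, $-m$, $F$ and $(F-k)^+$ for $k\ge0$ are envelopes. Let $U\phi$ be the $\va$-solution on $[-1,0]$ with value $\phi$ at $t=-1$, and put $t_1=-1+\frac1{2\Lambda}\le-\frac12$. For every envelope $\eta$, Lemma \ref{lem:envelope}(iii) gives
\begin{equation}\label{eq:U}
U\eta_1\le P\eta_\Gamma\quad\mbox{on }[-1,0],\qquad (U\eta_1)(t_1)\ge\eta_{1/2}.
\end{equation}

\emph{Step 1.} The functions $\phi_1=M_1-u(-1)$ and $\phi_2=u(-1)-m_1$ are nonnegative, and their sum is $F_1$. By linearity and \eqref{eq:U},
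\[
u=UM_1-U\phi_1\le PM_\Gamma-U\phi_1,\qquad -u=U(-m_1)-U\phi_2\le-Pm_\Gamma-U\phi_2.
\]
Take maxima over $[-1/2,0]$ and add. This gives $F_{1/2}\le PF_\Gamma-\gamma$, where
\[
\gamma=\min_{[-1/2,0]}U\phi_1+\min_{[-1/2,0]}U\phi_2.
\]
Set $Y=(F_{1/2}-\gamma)^+$. Since $F_{1/2}\le Y+\gamma$, we obtain
\begin{equation}\label{eq:half}
2F_{1/2}\le Y+PF_\Gamma.
\end{equation}

\emph{Step 2.} We show that $Y$ is small. Fix $K>1$, put $R=e^K$, and assume $\va<1/K$. Given $k>0$, let $k'=kR/(R-1)$ and
\[
\xi=\min\{1,R(F_1-k)^+/F_1\},
\]
with $\xi=0$ where $F_1=0$. Then
\[
R(F_1-k)^+-R(F_1-k')^+\le\xi F_1\le R(F_1-k)^+.
\]
Let $w_i=U(\xi\phi_i)$ for $i=1,2$, so that $0\le w_i\le U\phi_i$ and $w_1+w_2=U(\xi F_1)$. By \eqref{eq:U},
\[
w_i\le RP(F_\Gamma-k)^+,\qquad w_1(t_1)+w_2(t_1)\ge R(F_{1/2}-k)^+-RP(F_\Gamma-k')^+.
\]
Apply Lemma \ref{lem:persist} to $w_i$, with $h=1/(2\Lambda)$ and $m=R\|(F_\Gamma-k)^+\|_2$. We obtain $z_i\ge0$ with $\|z_i\|_2\le\Lambda K^{-1/2}m$ such that
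\[
\gamma\ge\frac{w_1(t_1)+w_2(t_1)-z_1-z_2}{R}\ge(F_{1/2}-k)^+-P(F_\Gamma-k')^+-\frac{z_1+z_2}R.
\]
Hence $(Y-k)^+\le P(F_\Gamma-k')^++(z_1+z_2)/R$, and
\begin{equation}\label{eq:goodlambda}
\|(Y-k)^+\|_2^2\le2\|(F_\Gamma-k')^+\|_2^2+\frac{8\Lambda^2}K\|(F_\Gamma-k)^+\|_2^2.
\end{equation}

\emph{Step 3.} The function $Y$ does not depend on $k$. For $q>2$ and $y\ge0$ we have $\int_0^\infty k^{q-3}[(y-k)^+]^2\,\ud k=c_qy^q$. Multiplying \eqref{eq:goodlambda} by $k^{q-3}$ and integrating in $k$, we find
\[
\|Y\|_q^q\le\Big(2(1-R^{-1})^{q-2}+\frac{8\Lambda^2}K\Big)\|F_\Gamma\|_q^q\le b\,\|F_\Gamma\|_q^q,\qquad b=\frac{9\Lambda^2}K,
\]
provided $q$ is large in terms of $K$. Since $P$ is a contraction on $L^q$, \eqref{eq:half} yields
\[
\|F_{1/2}\|_q^q\le\Big(\frac{1+b^{1/q}}2\Big)^q\|F_\Gamma\|_q^q.
\]
The factor on the right tends to $\sqrt b$ as $q\to\infty$. Choose first $K$ so that $\sqrt b<\delta$, and then $q_0$.
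\end{proof}

The freedom to choose $\delta$ compensates for the loss in \eqref{eq:ultra}.

\begin{thm}\label{thm:time}
Assume \eqref{eq:S}, and let $r>1+N/2$. Let $u$ be a strong solution of \eqref{eq:abstract} on $[-1,0]$, and let $\cN$ be as in Theorem \ref{thm:bounded}. There are $\alpha\in(0,1)$, depending only on $\Lambda,N,r$, and $C$, depending also on $S$ and $\mu(X)$, such that for all $s,t\in[-1/2,0]$ and $\theta>0$,
\[
\|u(t)-u(s)\|_\infty\le C\cN|t-s|^\alpha,\qquad \|u(t)-P_\theta u(t)\|_\infty\le C\cN\theta^\alpha.
\]
\end{thm}

\begin{proof}
Let $\delta=(2\Gamma)^{-N}$, and fix $q\ge q_0$ with $N/q<\beta$. Fix $t\in[-1/2,0]$ and put $F_\tau=\osc_{[t-\tau,t]}u$. Suppose $\Gamma\tau\le1/4$, and write $u=u_0+\cT f$ on $[t-\Gamma\tau,t]$. By Theorems \ref{thm:krylov} and \ref{thm:bounded}, $|\cT f|\le C\cN\tau^\beta$, and $u_0$ is a bounded solution of the homogeneous equation. Proposition \ref{prop:decay} gives
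\[
\|F_{\tau/2}\|_q\le(2\Gamma)^{-N/q}\|F_{\Gamma\tau}\|_q+C\cN\tau^\beta.
\]
Iterating, we obtain $\|F_\tau\|_q\le C\cN\tau^{N/q}$ for $\tau\le1/4$.

By \eqref{eq:sandwich}, the functions $u_0(s)$ for $s\in[t-\tau,t]$ lie between $P_\tau\min u_0$ and $P_\tau\max u_0$, where the extrema are taken over $[t-\Gamma\tau,t]$. So does $P_\tau u_0(t)$. Therefore, by \eqref{eq:ultra},
\[
\|F_\tau\|_\infty+\|u(t)-P_\tau u(t)\|_\infty\le C\tau^{-\frac N{2q}}\|F_{\Gamma\tau}\|_q+C\cN\tau^\beta\le C\cN\tau^{\frac N{2q}}.
\]
This proves the theorem with $\alpha=N/(2q)$, since larger values of $\tau$ are covered by Theorem \ref{thm:bounded}.
\end{proof}

\subsection{Interior H\"older estimates and the Harnack inequality}

In this subsection $L=-\dv(A\nabla)$, and constants depend only on $n$ and $\Lambda$ unless stated otherwise. Write $Q_r(y,s)=B_r(y)\times(s-r^2,s]$ and $Q_r=Q_r(0,0)$. A solution of \eqref{eq:mixed} in a cylinder $Q$ is a function with $u,\nabla u,\pa_tu\in L^2(Q)$ that satisfies the equation in the sense of distributions. The condition on $\pa_tu$ gives a meaning to $a\pa_tu$. Its norm does not enter the estimates.

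\begin{lem}\label{lem:ut}
If $u$ is a solution in $Q_2$, then $\|\pa_tu\|_{L^2(Q_1)}\le C\|u\|_{L^2(Q_2)}$.
\end{lem}

\begin{proof}
Let $0\le\eta\le1$ be smooth, equal to $1$ in $Q_1$, and zero near the parabolic boundary of $Q_2$. Since $A$ is symmetric and independent of $t$, Steklov averages justify testing with $\eta^4\pa_tu$. This gives $\iint\eta^4|\pa_tu|^2\le C\iint\eta^2|\nabla u|^2$. Testing with $\eta^2u$ gives $\iint\eta^2|\nabla u|^2\le C\iint(u^2+\eta^2|u||\pa_tu|)$. Young's inequality finishes the proof.
\end{proof}

For a ball $D=B_r(y)$, let $P^D_\theta$ be the Dirichlet heat semigroup of $L$ in $D$, and let $(\lambda_D,\phi_D)$ be the first eigenpair, with $\sup\phi_D=1$. We use the following standard consequences of the De Giorgi-Nash-Moser theory \cite{Moser,Aronson}. First, $\lambda_D\le Cr^{-2}$, and $\phi_D\ge c$ in $B_{r/2}(y)$. Second,
\begin{equation}\label{eq:kernel}
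P^D_\theta\one_E\ge c(\theta/r^2)\,r^{-n}|E|\quad\mbox{in }B_{r/2}(y),\quad\mbox{for every }E\subset B_{r/2}(y).
\end{equation}

\begin{lem}\label{lem:lower}
Let $u\ge0$ be a solution in $D\times I$.
\begin{itemize}
\item[(i)] $u(t)\ge P^D_\theta\big(\min_{[t-\Lambda\theta,t]}u\big)$ whenever $[t-\Lambda\theta,t]\subset I$.
\item[(ii)] If $u(t_0)\ge\phi_D$, then $u(t)\ge e^{-\lambda_D(t-t_0)}\phi_D$ for $t\in I$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cL$ be the Dirichlet realization of $L$ in $D$. For a.e.\ $t$, the function $y=u-J_\va(u-\va a\pa_tu)$ solves $y+\va Ly=0$ in $D$, and $y-u\in H^1_0(D)$. By the maximum principle, $y\ge0$. The right side of \eqref{eq:approx} equals $y/\va$, so $u^\va$ is an $\va$-supersolution, and (i) follows from Theorem \ref{thm:existence}. Since $\cL_\va\phi_D\le\lambda_D\phi_D$, the function $e^{-\lambda_D(t-t_0)}\phi_D$ is an $\va$-subsolution. This proves (ii).
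\end{proof}

\begin{thm}\label{thm:harnack}
Assume \eqref{eq:ellip}, and let $u$ be a solution of \eqref{eq:mixed} in $Q_2$. There are $\alpha\in(0,1)$ and $C>0$, depending only on $n$ and $\Lambda$, such that
\[
\|u\|_{C^{\alpha,\alpha/2}(Q_1)}\le C\|u\|_{L^2(Q_2)}.
\]
If $u\ge0$, then
\[
\sup_{B_1\times(-3,-2)}u\le C\inf_{B_1\times(-1,0)}u.
\]
\end{thm}

\begin{proof}
\emph{Step 1: bounded solutions.} Suppose $0\le u\le1$ in $Q_2$. By Lemma \ref{lem:ut},
\[
\int_{B_1}\Big(\osc_{[-2h,0]}u\Big)^2\,\ud x\le Ch\quad\mbox{for }h\le1/4.
\]
Fix $h$ so small that $\osc_{[-2h,0]}u\le1/2$ on at least half of $B_{1/2}$. At each such point, $\min_{[-2h,0]}u\ge1/4$ or $\max_{[-2h,0]}u\le3/4$. Replacing $u$ by $1-u$ if necessary, we may assume that the first alternative holds on a set $E\subset B_{1/2}$ with $|E|\ge|B_{1/2}|/4$. Lemma \ref{lem:lower}(i), with $D=B_1$ and $\theta=h/\Lambda$, and \eqref{eq:kernel} give $u\ge c$ in $B_{1/2}\times[-h,0]$.

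By scaling and iteration, bounded solutions are continuous, and
\begin{equation}\label{eq:oscdecay}
\sup_{Q_s(z)}u-\inf_{Q_s(z)}u\le C(s/r)^\alpha\sup_{Q_r(z)}|u|,\qquad 0<s\le r.
\end{equation}
Let $u$ be a bounded solution in $Q_{3/2}$, and let $1\le r<R\le3/2$. For $z\in Q_r$, compare $u(z)$ with the mean of $u$ over $Q_{c(R-r)}(z)$, where $c$ is small. By \eqref{eq:oscdecay},
\[
\sup_{Q_r}|u|\le\frac12\sup_{Q_R}|u|+C(R-r)^{-\frac{n+2}2}\|u\|_{L^2(Q_{3/2})}.
\]
The iteration lemma \cite[Lemma 1.1]{GG} and \eqref{eq:oscdecay} now give
\begin{equation}\label{eq:apriori}
\|u\|_{C^{\alpha,\alpha/2}(Q_1)}\le C\|u\|_{L^2(Q_{3/2})}.
\end{equation}

\emph{Step 2: general solutions.} On $D=B_{7/4}$ let $\eta=\min\{1,7-4|x|\}$. Let $\cL$ be associated with the closure in $L^2(D,\eta^2\ud x)$ of the form $\int_D\eta^2A\nabla\phi\cdot\nabla\phi$, $\phi\in H^1(D)$. Let $\zeta(t)$ be smooth, with $\zeta(-4)=0$ and $\zeta=1$ on $[-9/4,0]$. Testing \eqref{eq:mixed} with $\eta^2\phi$ shows that $\zeta u=\cT f$, where
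\[
f=a\zeta'u-2\zeta\eta^{-1}A\nabla u\cdot\nabla\eta\in L^2(\eta^2\ud x\,\ud t).
\]
Note that $f=0$ in $Q_{3/2}$. Let $f_j=((-j)\vee f)\wedge j$. By Theorem \ref{thm:existence}, the functions $\cT f_j$ are bounded, solve \eqref{eq:mixed} in $Q_{3/2}$, and converge to $u$ in $L^2(Q_{3/2})$. So \eqref{eq:apriori} holds for $u$. By scaling, $u$ is continuous in $Q_2$.

\emph{Step 3: expansion of positivity.} Let $u\ge0$. Suppose that $u(\cdot,s)\ge\ell$ in $B_r(y)$, and that $B_{4r}(y)\times[s,s+Tr^2]\subset Q_2$ with $T\ge1$. Lemma \ref{lem:lower}(ii) in $B_r(y)$ gives $u\ge c(T)\ell$ in $B_{r/2}(y)\times[s,s+Tr^2]$. Then Lemma \ref{lem:lower}(i) in $B_{4r}(y)$, with $\theta=r^2/\Lambda$, gives
\begin{equation}\label{eq:expand}
u\ge c(T)\ell\quad\mbox{in }B_{2r}(y)\times[s+r^2,s+Tr^2].
\end{equation}
Consequently there is $\gamma>0$ such that, for $|y|\le3/2$, $s\in[-7/2,-2]$ and $r\le1/32$,
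\begin{equation}\label{eq:chain}
u(\cdot,s)\ge\ell\ \mbox{ in }B_r(y)\quad\Longrightarrow\quad u\ge cr^\gamma\ell\ \mbox{ in }B_1\times[-1,0].
\end{equation}
Indeed, apply \eqref{eq:expand} with $T=1$ to double the radius until it exceeds $1/32$. Then apply it at most $80$ times with radius $1/32$ to move the center to any given point of $B_1$. All this takes time less than $1/2$. A last application, with $T\le2^{12}$, reaches $t=0$.

\emph{Step 4: the Harnack inequality.} We use the point selection argument of Krylov-Safonov \cite{KS}. Let $K(\tau)=\overline B_{1+\tau}\times[-3-\tau^2,-2]$, and let
\[
H=\max_{0\le\tau\le1/2}\ (1/2-\tau)^\gamma\max_{K(\tau)}u.
\]
We may assume $H>0$. Let the maximum be attained at $\tau_0$ and $(y,s)\in K(\tau_0)$. Put $\delta=(1/2-\tau_0)/2$ and $\ell=u(y,s)=(2\delta)^{-\gamma}H$. Since $Q_\delta(y,s)\subset K(\tau_0+\delta)$, we have $u\le2^\gamma\ell$ in $Q_\delta(y,s)$. By \eqref{eq:oscdecay}, $u(\cdot,s)\ge\ell/2$ in $B_{c\delta}(y)$ for a small $c$. Now \eqref{eq:chain} gives
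\[
\inf_{B_1\times[-1,0]}u\ge c\delta^\gamma\ell\ge cH\ge c\max_{K(0)}u.\qedhere
\]
\end{proof}

\subsection{The Cauchy-Dirichlet problem}

We return to \eqref{eq:weighted}, with $\rho$ in place of $\omega^p$.

\begin{thm}\label{thm:boundary}
Let $(g,\rho)$ be as in {\rm(a)}, {\rm(b)} or {\rm(c)} of Section \ref{sec:weights}, and let $1\le a\le\Lambda$ be measurable. There are $r<\infty$, $\alpha>0$ and $C>0$, depending only on $\Omega,L,g,p$ and $\Lambda$, with the following property. Suppose that $u\in L^2(-1,0;\cF_0)$, that $\pa_tu\in L^2(\rho\,\ud x\,\ud t)$, and that
\[
a\rho\,\pa_tu+Lu=\rho gf\quad\mbox{weakly in }\Omega\times(-1,0).
\]
Put $\cN=\|u\|_{L^2(\rho\,\ud x\ud t)}+\|f\|_{L^r(\rho g^2\ud x\ud t)}$. Then, for $s,t\in[-1/2,0]$ and a.e.\ $x\in\Omega$,
\[
|u(x,t)|\le C\cN g(x),\qquad |u(x,t)-u(x,s)|\le C\cN g(x)|t-s|^\alpha.
\]
In case {\rm(c)} we have in addition $\|u/g\|_{C^\alpha(\overline\Omega\times[-1/2,0])}\le C\cN$.
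\end{thm}

\begin{proof}
The function $w=u/g$ is a strong solution of \eqref{eq:abstract} for the operator $\cL$ of Proposition \ref{prop:transform}. So the first two estimates are Theorems \ref{thm:bounded} and \ref{thm:time}.

In case (c) we claim that, for some $\beta_0>0$,
\begin{equation}\label{eq:elliptic}
|\cL^{-1}\phi(x)-\cL^{-1}\phi(y)|\le C|x-y|^{\beta_0}\|\phi\|_\infty.
\end{equation}
Let $\|\phi\|_\infty=1$ and $|x-y|=\delta^2$, with $\delta$ small. Split $\phi=\phi_1+\phi_2$, where $\phi_1=\phi\one_{B_\delta(x)}$. With $W$ and $\vartheta$ from Proposition \ref{prop:transform}, H\"older's inequality and \eqref{eq:hardy} give
\[
\mu(B_\delta(x)\cap\Omega)\le C\int_{B_\delta(x)\cap\Omega}g^2W^\vartheta\le C\delta^{n(1-\vartheta)}.
\]
By \eqref{eq:green}, $\|\cL^{-1}\phi_1\|_\infty$ is bounded by a constant times a positive power of $\delta$. The function $h=g\cL^{-1}\phi_2\in H^1_0(\Omega)$ solves $Lh=0$ in $\Omega\cap B_\delta(x)$, and $|h|\le Cg$. If $B_\delta(x)$ does not meet $E$, then $Lg=0$ there too. The interior Harnack inequality and the boundary Harnack inequality of Caffarelli-Fabes-Mortola-Salsa \cite{CFMS} then bound the oscillation of $h/g$ on $\Omega\cap B_s(x)$ by $C(s/\delta)^{\beta_1}$, for some $\beta_1>0$ and all $s\le\delta$. If $B_\delta(x)$ meets $E$, the same bound follows from the interior H\"older estimates for $h$ and $g$, since $g\ge c$ near $E$. Taking $s=2\delta^2$ proves \eqref{eq:elliptic}.

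Fix $t$ and write $w=w(t)$. Since $J_\theta=\int_0^\infty e^{-s}P_{s\theta}\,\ud s$, Theorem \ref{thm:time} gives $\|w-J_\theta w\|_\infty\le C\cN\theta^\alpha$. Hence $\|\cL J_\theta w\|_\infty\le C\cN\theta^{\alpha-1}$. By \eqref{eq:elliptic},
\[
|w(x)-w(y)|\le C\cN\big(\theta^\alpha+\theta^{\alpha-1}|x-y|^{\beta_0}\big).
\]
Choose $\theta=|x-y|^{\beta_0}$ and decrease $\alpha$.
\end{proof}

\begin{rem}
By Theorem \ref{thm:existence}, the problem with $u(\cdot,-1)=0$ has a unique solution in this class. Extending $u$ and $f$ by zero to $t<-1$, we see that the estimates then hold up to the initial time, with $\cN$ replaced by the norm of $f$.
\end{rem}

\section{Analyticity for the nonlinear equations}\label{sec:nonlinear}

As in \cite{BFR,BII}, we understand \eqref{eq:nonlinear} in the weak dual sense,
\begin{equation}\label{eq:dual}
\pa_tG[v^{p+1}]=-v,
\end{equation}
where the time derivative is distributional. In this section $I$ is an open interval.

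\subsection{Solutions between two positive constants}

\begin{lem}\label{lem:strong}
Assume \eqref{eq:S}. Let $w$ be bounded on $X\times I$, and let $b$ be a nondecreasing function that is Lipschitz on the range of $w$. If $\pa_t\cL^{-1}b(w)=-w$, then $b(w)\in H^1_{loc}(I;L^2)$, $w\in L^2_{loc}(I;D(\cL))$, and $\pa_tb(w)+\cL w=0$.
\end{lem}

\begin{proof}
Let $V=\cL^{-1}b(w)$, and write $\delta V(t)=V(t+h)-V(t)$. Then $\|\delta V\|_2\le Ch$. The function $E=\cE(\delta V)=\langle\delta b(w),\delta V\rangle$ is absolutely continuous, and
\[
E\le Ch\|\delta b(w)\|_2,\qquad E'=-2\langle\delta b(w),\delta w\rangle\le-c\|\delta b(w)\|_2^2.
\]
Multiplying the second inequality by $\zeta^2$, with $\zeta\in C_c^\infty(I)$, and integrating, we get $\|\zeta\,\delta b(w)\|_{L^2(X\times I)}\le Ch$. Hence $b(w)\in H^1_{loc}(I;L^2)$, and $w=-\cL^{-1}\pa_tb(w)$.
\end{proof}

\begin{prop}\label{prop:analytic}
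Assume \eqref{eq:S} and $p>-1$. Let $w$ lie between two positive constants on $X\times I$, and suppose $\pa_t\cL^{-1}w^{p+1}=-w$. Then $t\mapsto w(t)$ is real analytic from $I$ to $L^\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:strong}, $w$ is locally in time a strong solution of $a\pa_tw+\cL w=0$ with $a=(p+1)w^p$. This coefficient lies between two positive constants. By Theorem \ref{thm:time}, after a normalization, \emph{$a$ is continuous from $I$ to $L^\infty$}. From here we use maximal regularity and the parameter trick of Angenent \cite{Ang}.

Fix $t_*\in I$ and $q>1+N/2$. For $I_\delta=[t_*-\delta,t_*+\delta]$, let $\mathbb E_\delta$ be the Banach space of $y\in H^1(I_\delta;L^2)\cap L^2(I_\delta;D(\cL))$ with $y(t_*-\delta)=0$ and
\[
\|y\|_{\mathbb E_\delta}=\|\pa_ty\|_{L^q(X\times I_\delta)}+\|\cL y\|_{L^q(X\times I_\delta)}<\infty.
\]
By Theorem \ref{thm:krylov}, $\|y\|_{L^\infty}\le C\|y\|_{\mathbb E_\delta}$, uniformly for small $\delta$.

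Lamberton \cite{Lam} proved that if $\cL_*$ is associated with a Dirichlet form and $1<q<\infty$, then the solution of $\pa_ty+\cL_*y=f$ with zero initial value satisfies $\|\pa_ty\|_{L^q}+\|\cL_*y\|_{L^q}\le C\|f\|_{L^q}$, with $C$ independent of the time interval. Put $a_*=a(\cdot,t_*)$, and apply this to $\cL_*=a_*^{-1}\cL$, which is associated with $\cE$ on $L^2(a_*\mu)$. Since $a-a_*$ is uniformly small on $I_\delta$ for small $\delta$, a Neumann series shows that
\[
a\pa_t+\cL:\ \mathbb E_\delta\to L^q(X\times I_\delta)
\]
is an isomorphism, whose inverse is bounded independently of $\delta$. Let $\zeta(t)$ vanish at $t_*-\delta$ and equal $1$ near $t_*$. Then $(a\pa_t+\cL)(\zeta w)=a\zeta'w$ is bounded, so $\zeta w\in\mathbb E_\delta$ by uniqueness. Thus $\pa_tw$ and $\cL w$ belong to $L^q$ near $t_*$. Decrease $\delta$ so that this holds on $I_{2\delta}$.

The map
\[
\Psi(y,\nu)=(p+1)(w+y)^p\,\pa_t(w+y)+\nu\cL(w+y)
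\]
is real analytic from a neighborhood of $(0,1)$ in $\mathbb E_\delta\times\R$ to $L^q(X\times I_\delta)$. It satisfies $\Psi(0,1)=0$ and
\[
D_y\Psi(0,1)y=a\pa_ty+\cL y+p(p+1)w^{p-1}(\pa_tw)\,y.
\]
The last term has operator norm at most $C\|\pa_tw\|_{L^q(X\times I_\delta)}$, which tends to zero with $\delta$. So $D_y\Psi(0,1)$ is invertible for small $\delta$. By the analytic implicit function theorem, the zeros of $\Psi$ near $(0,1)$ form an analytic curve $\nu\mapsto y(\nu)$.

Put $t_0=t_*-\delta$ and $y_\nu(t)=w(t_0+\nu(t-t_0))-w(t)$. Then $\Psi(y_\nu,\nu)=0$, and $y_\nu\to0$ in $\mathbb E_\delta$ as $\nu\to1$. Hence $y_\nu=y(\nu)$ for $\nu$ near $1$. Evaluating at $t_*$, we conclude that $\nu\mapsto w(t_0+\nu\delta)\in L^\infty$ is analytic near $\nu=1$.
\end{proof}

\subsection{Two-sided bounds for fast diffusion}

To apply Proposition \ref{prop:analytic} we need the counterpart of the bounds of \cite{DKV} in a general domain.

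\begin{lem}\label{lem:twosided}
Let $p>0$, let $v\ge0$ be a nontrivial bounded solution of \eqref{eq:dual} in $\Omega\times(0,\infty)$, and let $T=\sup\{t:v(t)\not\equiv0\}$. For $0<t_1<t_2<T$ there is a set $E$ with $|E|>0$ such that $g=G\one_E$ satisfies
\[
cg\le v\le Cg\quad\mbox{in }\Omega\times[t_1,t_2].
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:strong}, $v^{p+1}\in H^1_{loc}((0,\infty);L^2)$, and \eqref{eq:nonlinear} holds a.e. We use Kato's inequality in the form
\begin{equation}\label{eq:kato}
\int_{\{\phi>k\}}L\phi\,\ud x\ge0\quad\mbox{for }\phi\in D(L),\ k\ge0.
\end{equation}
For $L_\va$ it follows from $J_\va\phi\le J_\va(\phi-k)^++k$, and one lets $\va\to0$. Suppose that $\bar v=\phi+k(t)\ge0$, with $k\ge0$, $\phi(t)\in D(L)$ and $\pa_t\bar v^{p+1}+L\phi\ge0$. By \eqref{eq:kato}, $\int(v^{p+1}-\bar v^{p+1})^+$ is nonincreasing. This is our comparison principle.

For $\nu>1$ and $t_0>0$, compare $v$ with the solution $\nu^{-1/p}v(t_0+\nu(t-t_0))$, and let $t_0\to0$. This gives the B\'enilan-Crandall inequality \cite{BC}:
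\begin{equation}\label{eq:BC}
t^{-1/p}v(x,t)\ \mbox{ is nonincreasing in }t.
\end{equation}
So it suffices to prove the lower bound at $t_2$ and the upper bound at $t_1$.

\emph{Lower bound.} Increasing $t_2$ slightly, we may assume by \eqref{eq:BC} that $v_2=v(t_2)\not\equiv0$ lies in $D(L)$ and satisfies $Lv_2+bv_2^{p+1}\ge0$, with $b=(p+1)/(pt_2)$. Choose $\delta>0$ so that $E=\{v_2>\delta\}$ has positive measure. By Proposition \ref{prop:transform}, case (b), and \eqref{eq:green}, we have $G[g^{p+1}]=g\cL^{-1}1\le Cg$. Therefore, for small $\va$, the function $\psi=\va g-b\va^{p+1}G[g^{p+1}]$ satisfies
\[
\va g/2\le\psi\le\va g\le\delta,\qquad L\psi+b\psi^{p+1}\le\va\one_E.
\]
The set $Z=\{\psi>v_2\}$ is disjoint from $E$, so $L(\psi-v_2)<0$ on $Z$. By \eqref{eq:kato}, $|Z|=0$. Thus $v_2\ge\va g/2$.

\emph{Upper bound.} Let $h=t_1/2$. Integrating \eqref{eq:dual} and using \eqref{eq:BC}, as in \cite{BII}, we get
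\[
v(h)\le C\int_{h/2}^hv\,\ud t\le CG[v(h/2)^{p+1}]\le C\,G1.
\]
For $s>0$, the function $y=G\one_{\{g>s\}}-\|G1\|_\infty g/s$ is nonpositive on $\{g>s\}$, and $Ly\le0$ elsewhere. Hence $\cE_0(y^+)\le\int y^+Ly\le0$, and so $y\le0$. Moreover, $\|G\one_{\{g\le s\}}\|_\infty\to0$ as $s\to0$, by \eqref{eq:green}. It follows that for every $\va>0$ there is $M$ with $v(h)\le Mg+\va$.

For $t\in[h,2h]$ put $\tau=(2h-t)/h\in[0,1]$ and
\[
\bar v=M(2-\tau)g+\va\tau^{1+1/p}(1+G1).
\]
Then $\bar v(h)\ge v(h)$. We have $\bar v=\phi+k$, with $k=\va\tau^{1+1/p}$ and $L\phi\ge k$. At a point where $\pa_t\bar v<0$, necessarily $Mg\le C\va\tau^{1/p}$. There $\bar v\le C\va\tau^{1/p}$ and $h\,\pa_t\bar v\ge-C\va\tau^{1/p}$, with $C$ independent of $M$ and $\va$. So everywhere
\[
\pa_t\bar v^{p+1}\ge-C\va^ph^{-1}k.
\]
Choose $\va$ with $C\va^p\le h$. The comparison principle then gives $v(t_1)\le\bar v(2h)=2Mg$.
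\end{proof}

\subsection{Analyticity up to the boundary}

\begin{thm}\label{thm:analytic}
Let $v\ge0$ be a nontrivial solution of \eqref{eq:dual} in $\Omega\times(0,\infty)$, in one of the following situations.
\begin{itemize}
\item[(i)] $p>0$, $\Omega$ is any bounded domain, $L$ is $-\dv(A\nabla)$ or $(-\Delta)^\sigma$, $v$ is bounded, and $T$ is its extinction time.
\item[(ii)] $-1<p<0$, $\Omega$ is a bounded $C^{1,1}$ domain, $L=(-\Delta)^\sigma$, $v^{p+1}$ is the weak dual solution of \cite{BFR} with a nonnegative initial datum in $L^1(\Omega,d^\sigma\ud x)$, and $T=\infty$.
\end{itemize}
Then, for every $t_*\in(0,T)$, the map $t\mapsto v(t)/v(t_*)$ is real analytic from $(0,T)$ to $L^\infty(\Omega)$. In particular, for every $[t_1,t_2]\subset(0,T)$ there is $C$ such that
\[
|\pa_t^kv|\le C^k\,k!\,v\quad\mbox{in }\Omega\times[t_1,t_2],\qquad k=1,2,\dots.
\]
\end{thm}

\begin{proof}
Let $I\Subset(0,T)$ be an open interval containing $t_*$. In case (i), Lemma \ref{lem:twosided} shows that $v$ is comparable on $I$ to some $g=G\one_E$. In case (ii), the global Harnack principle \cite[Theorem 1.2]{BFR} states that $v$ is comparable to $d^\sigma$ on every compact subinterval of $(0,\infty)$. Here we take $g=G1$, which is also comparable to $d^\sigma$ \cite{Kul}.

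Let $\cL$ be given by Proposition \ref{prop:transform}, in case (b) or (a), respectively. Then $\cL^{-1}f=g^{-1}G[g^{p+1}f]$. Hence $w=v/g$ lies between two positive constants and satisfies $\pa_t\cL^{-1}w^{p+1}=-w$. By Proposition \ref{prop:analytic}, $w$ is analytic from $I$ to $L^\infty$, and so is $v(t)/v(t_*)=w(t)/w(t_*)$.
\end{proof}

\begin{rem}
It follows that $L\pa_t^kv=-\pa_t^{k+1}v^{p+1}$ is bounded by $C_kv^{p+1}$ for every $k\ge0$. Spatial regularity up to the boundary is thereby reduced to elliptic theory at a fixed time. For example, let $L=(-\Delta)^\sigma$ and let $\Omega$ be $C^{1,1}$. Then \cite[Theorem 1.2]{RS} gives $\pa_t^kv/d^\sigma\in C^\alpha(\overline\Omega)$ for all $k\ge0$ and all $\alpha<\sigma$, in both (i) and (ii). In case (ii), this was proved in \cite{HJX} for $k=0$ and some $\alpha>0$.
\end{rem}

\end{document}
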